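\documentclass[11pt]{amsart}
\usepackage{amssymb, amsmath}
\def\R{\mathbb R}
\def\F{\mathbb F}
\def\ric{\mathrm{Ric}}
\def\dv{\mathrm{div}}
\def\dist{\mathrm{dist}}
\def\fr{\mathrm{fill}}
\def\vol{\mathrm{vol}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemm}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem*{rmk}{Remark}

\title[Min-max rigidity of the sphere]{Sharp Euclidean filling radius and min-max rigidity of the sphere in all dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a sharp min-max characterization of the round sphere by scalar curvature that holds in every dimension. If a closed $n$-manifold has scalar curvature at least $n(n-1)$, then each of its $1$-Lipschitz images in Euclidean space, of any codimension, has filling radius at most one. Equality occurs only for the standard embedding of the unit sphere. No assumption is made on Ricci curvature, spin structure or orientability.
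\end{abstract}

\maketitle

\section{Introduction}

Let $(M,g)$ be a closed connected Riemannian manifold of dimension $n\geq 2$ whose scalar curvature satisfies $R\geq n(n-1)$. Such a manifold can have arbitrarily large volume and diameter, and yet one expects min-max methods to show that it is no larger than the unit sphere. For $n=3$ this was established by Marques and Neves \cite{MN}: a metric on $S^3$ with $R\geq 6$ other than the unit round one has a minimal sphere of area less than $4\pi$. Their theorem was extended to all closed three-manifolds in \cite{Song}, and to maps between three-manifolds in \cite{MN2}. These proofs depend on the Gauss--Bonnet formula for hypersurfaces. Here we obtain a sharp min-max theorem, with rigidity, for every $n$.

Our invariant is the Euclidean version of Gromov's filling radius \cite{Gromov-filling}. Fix a coefficient field $\F$, which is $\mathbb Z_2$ or, if $M$ is oriented, either $\mathbb Z_2$ or $\mathbb Q$. Given a continuous map $F:M\to\R^m$, let $\Lambda_F$ be the collection of singular $(n+1)$-chains in $\R^m$ whose boundary is the image under $F$ of a fundamental cycle of $M$. The {\it filling radius} of $F$ is
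$$
\fr(F)=\inf_{T\in\Lambda_F}\ \sup_{y\in \mathrm{spt}\, T}\dist(y,F(M)).
$$
The {\it Euclidean filling radius} of $(M,g)$ is the intrinsic quantity
$$
W(M,g)=\sup\{\fr(F)\ :\ m\geq 1,\ F:(M,g)\to\R^m \mbox{ is $1$-Lipschitz}\}.
$$

Our main result is the following (Theorem \ref{thm.rigidity}).

\begin{thm}\label{main.1}
If $R\geq n(n-1)$, then
$$W(M,g)\leq 1,$$
and $W(M,g)=1$ only for the unit sphere $S^n$. Moreover, a $1$-Lipschitz map $F:M\to\R^m$ has $\fr(F)=1$ exactly when it is an isometry onto a round unit sphere in an affine $(n+1)$-plane.
\end{thm}

In particular, every cycle that links $F(M)$ passes within distance one of it. This is the conclusion of the Gehring link inequality of Bombieri and Simon \cite{BS}, with the upper bound on volume replaced by a lower bound on scalar curvature.

\begin{rmk}
A map $M\to S^n\subset\R^{n+1}$ whose degree is nonzero in $\F$ has filling radius one. So Theorem \ref{main.1} contains Llarull's theorem \cite{Llarull} for $1$-Lipschitz maps, without the spin assumption. That case was proved for $n=4$ in \cite{CWXZ}, and recently for all $n$ by Wang, Wang, Xie and Zhu \cite{WWXZ}.
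\end{rmk}

Like the width in \cite{MN}, the filling radius is realized by a stationary object. Suppose $M\subset\R^m$ is an embedded submanifold. A point $y\notin M$ is {\it critical} if it lies in the convex hull of its nearest points on $M$. This means that finitely many shortest segments from $y$ to $M$, with suitable positive weights, form a stationary net with free boundary on $M$. We have (Corollary \ref{cor.critical}):

\begin{thm}\label{main.2}
Let $M^n\subset\R^m$ be a closed connected submanifold with $R\geq n(n-1)$. Unless $M$ is a round unit sphere in an affine $(n+1)$-plane, it has a critical point $y$ with $\dist(y,M)<1$.
\end{thm}

These questions go back to Gromov, who conjectured that a positive lower bound on scalar curvature bounds the filling radius and the codimension two Urysohn width, and asked for the sharp inequalities (\cite{Gromov-filling}, \cite{Gromov-96}, \cite{Gromov-four}). The width conjecture was recently proved in \cite{OAI-width}, \cite{OAI-spectral}. This gives $W(M,g)\leq C(n)$ for a constant that is not sharp, and we use that theorem as an input.

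There is also a statement for manifolds with boundary (Corollary \ref{cor.boundary}). The unit ball shows that it is sharp.

\begin{thm}\label{main.3}
Let $Y$ be a compact connected $(n+1)$-manifold with $R\geq 0$, whose boundary is nonempty and has mean curvature $H\geq n$. Then every $1$-Lipschitz map $F:\partial Y\to\R^m$ has $\fr(F)\leq 1$.
\end{thm}

We now describe the proof. If a closed manifold $Z$ links $F(M)$ at a large distance, the Gauss map of the link is a map from $M\times Z$ to a sphere which has nonzero degree and contracts the directions tangent to $M$. A Schwarzschild neck over $M$ then turns the problem into a comparison between mean curvature and the trace norm of the differential (Theorem \ref{thm.degree}). We deduce this sharp comparison from the non-sharp width theorem by solving $m$ scalar equations of prescribed mean curvature, one after another. The point is that a steep weight near the boundary magnifies an arbitrarily small excess of mean curvature, so that no constant is lost.

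Several ingredients come from elsewhere. Families of maps to spheres were used in this subject by Gromov \cite{Gromov-96}, \cite{Gromov-four}, and for spin manifolds and $\F=\mathbb Q$ they can be treated by index theory. The trace norm comparison was studied with capillary hypersurfaces by Wang, Wang and Zhu \cite{WWZ} in low dimensions, and that method was extended to all dimensions in \cite{WWXZ}. These papers are the closest to our Theorem \ref{thm.degree}. We need a weighted and unoriented version, and our proof is different. The scalar curvature identity for graphs originates in the work of Schoen and Yau on the Jang equation \cite{SY}. We take its weighted form, the tangent prescription, and the idea of adding up the losses of successive graphs from \cite{OAI-volume}, \cite{OAI-spectral}. The expression \eqref{potential} is modelled on the Weitzenb\"ock formula for Callias operators (see \cite{CZ}).

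We do not prove that $R\geq n(n-1)$ forces a minimal surface of area at most $4\pi$ when $n\geq4$. Nor do we find the sharp constant for Gromov's original filling radius, in which the target is $L^\infty(M)$.

\section{Min-max fillings and linking}

In this section $M$ is a closed manifold of dimension $n\geq 2$. We allow it to be disconnected, so that the definitions apply to boundaries. All homology groups and degrees are taken in $\F$, and all manifolds are oriented when $\F=\mathbb Q$.

Write $U_r(F)$ for the open $r$-neighborhood of $F(M)$. Then
$$
\fr(F)=\inf\{r>0\ :\ F_*[M]=0 \mbox{ in } H_n(U_r(F))\}.
$$

\begin{lemm}\label{lemm.basic}
The number $\fr(F)$ is unchanged by the inclusion $\R^m\subset\R^{m+1}$. If $|F-F'|<\varepsilon$ on $M$, then $\fr(F)\leq\fr(F')+\varepsilon$.
\end{lemm}

\begin{proof}
Orthogonal projection retracts the $r$-neighborhood of $F(M)$ in $\R^{m+1}$ onto its $r$-neighborhood in $\R^m$. For the second statement, $F$ is homotopic to $F'$ inside $U_\varepsilon(F)$, and $U_r(F')\subset U_{r+\varepsilon}(F)$.
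\end{proof}

We will therefore always assume $m\geq n+2$. A $1$-Lipschitz map is a uniform limit of smooth maps whose Lipschitz constants tend to a limit at most one. After rescaling these maps, we see that smooth maps suffice in the definition of $W(M,g)$.

\begin{prop}\label{prop.critical}
Let $\iota:M\to\R^m$ be the inclusion of an embedded submanifold. Then there is a critical point $y$ with $\dist(y,M)=\fr(\iota)>0$.
\end{prop}

\begin{proof}
The number $w=\fr(\iota)$ is positive because a thin tubular neighborhood retracts onto $M$. The critical points form a closed subset of $\R^m\setminus M$. If none is at distance $w$, then for small $\varepsilon>0$ none has its distance in $[w-2\varepsilon,w+2\varepsilon]$. By the isotopy lemma for distance functions \cite{Grove}, the inclusion $U_{w-\varepsilon}(\iota)\subset U_{w+\varepsilon}(\iota)$ is then a homotopy equivalence. But $[M]$ is nonzero in the first set and zero in the second.
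\end{proof}

For a linear map $A$ between Euclidean spaces, $\|A\|$ denotes the {\it trace norm}, which is the sum of the singular values, and $|A|$ denotes the Hilbert--Schmidt norm. If $A$ has rank at most $n$, then $\|A\|\leq\sqrt n\,|A|$.

\begin{prop}\label{prop.link}
Let $F:(M,g)\to\R^m$ be smooth and let $0<r<\fr(F)$. There exist a closed manifold $Z$ of dimension $m-n-1$ and a smooth map $\Phi:M\times Z\to S^{m-1}$ of nonzero degree whose differential in the $M$ directions satisfies
$$\|d_M\Phi\|\leq \frac1r\|dF\|.$$
\end{prop}

\begin{proof}
Take $r<r'<\fr(F)$ and a compact smooth domain $P$ such that $U_r(F)\subset P\subset U_{r'}(F)$. Then $F_*[M]\neq0$ in $H_n(P)$. By Alexander duality the linking pairing
$$H_n(P)\times H_{m-n-1}(\R^m\setminus P)\to\F$$
is nondegenerate. By Thom's theorem \cite{Thom}, homology with coefficients in $\mathbb Z_2$ or $\mathbb Q$ is spanned by images of fundamental classes of closed manifolds. Hence there is a smooth map $z:Z\to\R^m\setminus P$, with $Z$ closed, whose linking number with $F$ is nonzero. Up to sign, this number is the degree of
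$$
\Phi(x,p)=\frac{F(x)-z(p)}{|F(x)-z(p)|}.
$$
Now $d_M\Phi$ is $dF$ followed by an orthogonal projection and divided by $|F(x)-z(p)|\geq r$. The estimate follows.
\end{proof}

The next two results are needed only for the equality case. The first is a known form of the Gehring link inequality \cite{BS}.

\begin{prop}\label{prop.volume}
We have $W(M,g)^n\,\vol(S^n)\leq\vol(M,g)$.
\end{prop}

\begin{proof}
Let $F$ be $1$-Lipschitz. We view $F_\#[M]$ as a flat chain modulo two if $\F=\mathbb Z_2$, and as an integral current if $\F=\mathbb Q$. It is a cycle of mass at most $\vol(M,g)$. Let $T$ be a filling of least mass. Almgren's optimal isoperimetric inequality \cite{Almgren}, which covers both kinds of chains, states that
$$
\mathbf M(T)\leq\omega_{n+1}\left(\frac{\mathbf M(\partial T)}{\vol(S^n)}\right)^{\frac{n+1}{n}},
$$
where $\omega_{n+1}$ is the volume of the unit ball in $\R^{n+1}$.

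Let $d$ be the largest distance from a point of $\mathrm{spt}\,T$ to $F(M)$, with $d=0$ if $T=0$. These chains compute the singular homology of open subsets of $\R^m$, so $\fr(F)\leq d$. The monotonicity formula gives $\omega_{n+1}d^{n+1}\leq\mathbf M(T)$, and the result follows.
\end{proof}

\begin{lemm}\label{lemm.round}
A $1$-Lipschitz map $F:S^n\to\R^m$ has $\fr(F)\geq1$ if and only if it is the restriction of an affine isometric embedding of $\R^{n+1}$.
\end{lemm}

\begin{proof}
The open unit neighborhood of a standard unit sphere retracts onto it, which proves one implication.

For the other, let $\gamma_a$, $|a|<1$, be the usual family of conformal maps of $S^n$. It has the property that $\gamma_a\to p$ almost everywhere as $a\to p\in S^n$. Let $\rho_a$ be the conformal factor, so that $|d\gamma_a(e)|=\rho_a|e|$. All integrals below use the uniform probability measure.

The map $y(a)=\int F\circ\gamma_a$ extends continuously to the closed ball, with boundary values $F$. If $\fr(F)\geq1$, there is thus an interior point $a$ with $\dist(y(a),F(S^n))\geq1$. The map $G=F\circ\gamma_a-y(a)$ has mean zero and $|G|\geq1$. By the Poincar\'e and H\"older inequalities,
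$$
1\leq\int|G|^2\leq\frac1n\int|dG|^2\leq\int\rho_a^2\leq\Big(\int\rho_a^n\Big)^{2/n}=1.
$$
Hence the components of $G$ are first eigenfunctions and $|G|\equiv1$. So $G$ is the restriction of a linear isometric embedding. It follows that $n=|dG|^2\leq n\rho_a^2$, and then that $\rho_a\equiv1$. Therefore $\gamma_a$ is an isometry, and $F$ has the stated form.
\end{proof}

\section{Mean curvature and degree}

A {\it weighted manifold} is a triple $(X,g,\phi)$ with $\phi\in C^\infty(X)$. Its weighted scalar curvature \cite{Perelman} is
$$
S(g,\phi)=R_g-2\Delta\phi-|d\phi|^2.
$$
We write $\dv_\phi U=\dv\, U+U(\phi)$ and $\Delta_\phi=\dv_\phi\nabla$. The weighted mean curvature of the boundary is $H_\phi=H+\partial_\nu\phi$, where $\nu$ points outward and Euclidean balls have $H>0$. We will use the identities
\begin{equation}\label{weight.change}
S(g,\phi+k)=S(g,\phi)-2\Delta_\phi k-|dk|^2,
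\end{equation}
\begin{equation}\label{ground.state}
(-4\Delta+R)e^{\phi/2}=S(g,\phi)e^{\phi/2}.
\end{equation}
By \eqref{ground.state}, the bound $S(g,\phi)\geq c$ implies $-4\Delta+R\geq c$ as quadratic forms on compactly supported functions.

This section is devoted to the following comparison theorem.

\begin{thm}\label{thm.degree}
Let $(Y,g,\phi)$ be a compact weighted manifold of dimension $m\geq4$ with $S(g,\phi)>0$. If a smooth map $\Phi:\partial Y\to S^{m-1}$ satisfies $\|d\Phi\|<H_\phi$ everywhere, then $\Phi$ has degree zero.
\end{thm}

The only obstruction to positive scalar curvature that we quote is the next one. It is Theorem 1.1 of \cite{OAI-spectral}, after scaling.

\begin{thm}[\cite{OAI-spectral}]\label{thm.width}
For each $m\geq4$ there is a constant $C_m$ with the following property. If $X$ is a complete connected $m$-manifold without boundary on which $-4\Delta+R\geq c>0$ as quadratic forms, then there is a continuous map from $X$ to a simplicial complex of dimension at most $m-2$ whose fibers have diameter at most $C_m/\sqrt c$.
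\end{thm}

We first localize it.

\begin{prop}\label{prop.local}
Given $m\geq4$ and $c>0$, there is $L=L(m,c)$ such that the following holds. Let $Y$ be a compact smooth domain in a closed weighted $m$-manifold $(X,g,\phi)$, and let $v:Y\to\R^m$ be a smooth map such that
\begin{itemize}
\item $\sum_a dv_a^2\leq g$,
\item $|v|>L$ on $\partial Y$,
\item $S(g,\phi)\geq c$ on $\{|v|\leq L\}$.
\end{itemize}
Then $v/|v|:\partial Y\to S^{m-1}$ has degree zero.
\end{prop}

\begin{proof}
Set $\mu=\sqrt{c/2}$ and $d=C_m/\mu$, and take $L>\max\{10\pi/\mu,\,8d\}$. Composing $|v|$ with a cutoff function, we get a smooth $G:X\to[-\pi,\pi]$ such that $G=\pi$ on $A=\{|v|\leq L/2\}$, $G=-\pi$ outside $\{|v|<L\}$, and $|dG|\leq5\pi/L\leq\mu/2$.

Proposition \ref{prop.complete} gives an open set $X'$ with $A\subset X'\subset\{|v|<L\}$, a complete metric $g'\geq g$ on $X'$, and a weight with weighted scalar curvature at least $c-\mu^2=\mu^2$. We apply Theorem \ref{thm.width} to the finitely many components of $X'$ that meet $A$. Since $v$ is $1$-Lipschitz on each of them, we obtain a continuous map from $A$ to a finite complex of dimension at most $m-2$ such that the image under $v$ of each fiber has diameter at most $d$.

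As $A$ is compact, it therefore has a finite open cover $\{O_i\}$ of multiplicity at most $m-1$ with $\mathrm{diam}\,v(O_i)<2d$. Choose points $x_i\in O_i$ and a subordinate partition of unity $\{\chi_i\}$, and put
$$\tilde v=\sum_i\chi_i\,v(x_i).$$
Then $|\tilde v-v|<2d<L/4$ on $A$, while $|v|=L/2$ on the frontier of $A$. By excision and homotopy invariance, the degree of $v/|v|$ on $\partial Y$ equals the degree of $\tilde v$ on the interior of $A$ over any point $y$ with $|y|<L/4$. But $\tilde v(A)$ lies in finitely many simplices of dimension at most $m-2$, so it misses some such $y$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.degree}]
We will enlarge the metric until Proposition \ref{prop.local} applies.

Let $t=-\dist(\cdot,\partial Y)$, and extend $\Phi$ to a collar so that it is constant along normal geodesics. We have $\Delta_\phi t=H_\phi$ on $\partial Y$. So there are $\tau,\eta>0$ such that
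$$
\Delta_\phi t-\|d\Phi\|\geq\eta\quad\mbox{on }\{-3\tau\leq t\leq0\}.
$$
Fix a constant $K$ so large that $K\geq\|d\Phi\|$ on this collar and $q=\sqrt{2K\eta}$ satisfies $\pi/q<\tau$. Let $\kappa(t)$ be a smooth nondecreasing function which vanishes for $t\leq-3\tau$ and equals $K$ for $t\geq-2\tau$. We define a new weight by
$$
\psi=\phi-\int_{-3\tau}^t\kappa(s)\,ds.
$$
By \eqref{weight.change},
\begin{equation}\label{new.weight}
S(g,\psi)=S(g,\phi)+2\kappa'+2\kappa\,\Delta_\phi t-\kappa^2.
\end{equation}

\medskip

{\bf Claim 1.} For every $\mu\geq K$ there is a smooth map $B:Y\to\R^m$ such that $B=\mu\sqrt m\,\Phi$ on $\{t\geq-\tau\}$ and
\begin{equation}\label{potential}
S(g,\psi)+|B|^2-2\|dB\|>0\quad\mbox{on }Y.
\end{equation}

\medskip

Because $\pi/q<\tau$, we can find a smooth function $\theta(t)$ with $0\leq\theta'\leq1$ and $0\leq\theta<\pi/q$ such that $\delta=q\tan(q\theta/2)$ vanishes for $t\leq-2\tau$ and equals $\mu\sqrt m-K$ for $t\geq-\tau$. Then $\delta$ is nondecreasing and
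$$2\delta'\leq 2K\eta+\delta^2.$$
Put $\sigma=\kappa+\delta$ and $B=\sigma(t)\Phi$, extended by zero outside the collar. We have $|B|=\sigma$ and $\|dB\|\leq\sigma'+\sigma\|d\Phi\|$. By \eqref{new.weight}, the left side of \eqref{potential} is at least
$$
S(g,\phi)+2\kappa\big(\Delta_\phi t-\|d\Phi\|\big)+2\delta\big(\kappa-\|d\Phi\|\big)+\delta^2-2\delta'.
$$
Notice that the terms $\kappa'$ and $\kappa^2$ have cancelled. Since $\kappa=K$ on the support of $\delta$, this expression is at least $S(g,\phi)>0$. The claim follows.

\medskip

Fix a smooth function $\chi(t)\geq1$ with $\chi=1$ for $t\leq-\tau$ and $\chi(0)=3$. Define $f:Y\to\R^m$ by
$$
f_a=\chi(t)\arctan(B_a/\mu),\qquad a=1,\dots,m.
$$
On $\{t\geq-\tau\}$ we have $f_a=\chi\arctan(\sqrt m\,\Phi_a)$, which does not depend on $\mu$. Some component of $\sqrt m\,\Phi$ has absolute value at least one, so
\begin{equation}\label{f.large}
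|f|_\infty\geq\frac\pi4\ \mbox{ on }\{t\geq-\tau\},\qquad |f|_\infty\geq\frac{3\pi}4\ \mbox{ on }\partial Y,
\end{equation}
where $|f|_\infty=\max_a|f_a|$. For a fixed $y\in\R^m$ we define, on the open set where $|f-y|_\infty<\pi/2$,
$$
B^y_a=\mu\tan(f_a-y_a),\qquad Q^y=S(g,\psi)+|B^y|^2-2\|dB^y\|.
$$

\medskip

{\bf Claim 2.} If $\mu$ is large, there are $c>0$ and $0<\varepsilon\leq\pi/12$ such that, for all $|y|\leq\varepsilon$, we have $Q^y\geq c$ wherever $Q^y$ is defined.

\medskip

Consider first the region $\{t\geq-\tau\}$ and any $|y|\leq\pi/12$. By \eqref{f.large}, the sum $T=\sum_a\tan^2(f_a-y_a)$ is at least $\tan^2(\pi/6)=1/3$. Neither $\psi$ nor $f$ depends on $\mu$ in this region. Hence, with $C$ independent of $\mu$,
$$
Q^y\geq-C+\mu^2T-C\mu(m+T).
$$
We fix $\mu\geq K$ so large that the right side is at least one for all $T\geq1/3$.

On the compact set $\{t\leq-\tau\}$ we have $|f|_\infty<\pi/2$ and $B^0=B$. There the claim follows from \eqref{potential} by continuity in $y$.

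\medskip

We now construct the graphs. Embed $Y$ in its double $X$, and extend $g$, $\psi$ and $f$ smoothly to $X$ in any way. Let $L=L(m,c)$ be given by Proposition \ref{prop.local}, and set $\ell=L/\varepsilon$. Starting from $(g_0,\psi_0)=(g,\psi)$, we define $(g_a,\psi_a)$ for $a=1,\dots,m$ as follows. By Proposition \ref{prop.existence}, applied to $(X,g_{a-1},\psi_{a-1})$, there is a smooth function $u_a$ with $|u_a-f_a|<\pi/2$ such that
$$
\dv_{\psi_{a-1}}U_a=b_a:=\mu\tan(u_a-f_a).
$$
Here $U_a=\ell\,\nabla u_a/J_a$ and $J_a=\sqrt{1+\ell^2|du_a|^2}$, all computed in the metric $g_{a-1}$. We then put
$$
g_a=g_{a-1}+\ell^2du_a^2,\qquad\psi_a=\psi_{a-1}-\log J_a.
$$

Since $U_a(u_a)\geq0$, we have $U_a(b_a)\geq-\alpha_a(U_a)$, where
$$\alpha_a=\mu\sec^2(u_a-f_a)\,df_a.$$
Applying Lemma \ref{lemm.graph} $m$ times gives
\begin{equation}\label{sum}
S(g_m,\psi_m)\geq S(g,\psi)+\sum_ab_a^2-2\sum_a\alpha_a(U_a).
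\end{equation}
The inverse metrics satisfy $g_a^{-1}=g_{a-1}^{-1}-U_a\otimes U_a$, and hence
$$
\sum_aU_a\otimes U_a=g^{-1}-g_m^{-1}\leq g^{-1}.
$$
In other words, the linear map $U:\R^m\to(T_xX,g)$ that sends $e_a$ to $U_a$ has operator norm at most one. Therefore
$$\sum_a\alpha_a(U_a)=\mathrm{tr}(\alpha\circ U)\leq\|\alpha\|,$$
with the trace norm taken in the original metric $g$.

Let $u=(u_1,\dots,u_m)$. If $x\in Y$ and $y=u(x)$, then at the point $x$ we have $b_a=-B^y_a$ and $\alpha=dB^y$. So \eqref{sum} and Claim 2 imply
$$
S(g_m,\psi_m)\geq c\quad\mbox{on }\{x\in Y:|u(x)|\leq\varepsilon\}.
$$
On $\partial Y$, the inequalities \eqref{f.large} and $|u-f|_\infty<\pi/2$ give $|u|>\pi/4>\varepsilon$. Finally $\sum_a\ell^2du_a^2\leq g_m$. Thus Proposition \ref{prop.local} applies to $v=\ell u$ on $(X,g_m,\psi_m)$, and $u/|u|$ has degree zero on $\partial Y$.

On $\partial Y$ the segment from $u$ to $f$ avoids the origin, by the same two inequalities. So does the segment from $f$ to $\Phi$, because $\langle f,\Phi\rangle>0$. We conclude that $\Phi$ has degree zero.
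\end{proof}

\section{Sharp estimates and rigidity results}

We begin by combining the two previous sections.

\begin{prop}\label{prop.boundary}
Let $(Y,g,\phi)$ be a compact weighted $(n+1)$-manifold with $S(g,\phi)>0$, and let $r>0$. If $F:\partial Y\to\R^m$ is smooth and $\|dF\|<rH_\phi$ everywhere, then $\fr(F)\leq r$.
\end{prop}

\begin{proof}
Suppose $\fr(F)>r$, and let $\Phi:\partial Y\times Z\to S^{m-1}$ be given by Proposition \ref{prop.link}. The manifold $Y\times Z$ has dimension $m\geq n+2\geq4$. We give it the weight $\phi$ and the metric $g+s^2g_Z$, where $g_Z$ is any metric on $Z$. Its weighted scalar curvature is $S(g,\phi)+s^{-2}R_{g_Z}$, and its boundary has weighted mean curvature $H_\phi$. Moreover
$$
\|d\Phi\|\leq\frac1r\|dF\|+\frac1s\|d_Z\Phi\|_{g_Z}.
$$
For large $s$ the hypotheses of Theorem \ref{thm.degree} hold. This is a contradiction, since $\Phi$ has nonzero degree.
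\end{proof}

\begin{cor}\label{cor.boundary}
Let $Y^{n+1}$ be compact and connected, with $R\geq0$ and with nonempty boundary satisfying $H\geq n$. Then $\fr(F)\leq1$ for every $1$-Lipschitz map $F:\partial Y\to\R^m$.
\end{cor}

\begin{proof}
We may assume that $F$ is smooth, so $\|dF\|\leq n$. Solve $\Delta k=-1$ with $k=0$ on $\partial Y$. For small $\varepsilon>0$ we have
$$S(g,\varepsilon k)\geq2\varepsilon-\varepsilon^2|dk|^2>0,\qquad H_{\varepsilon k}\geq n-C\varepsilon.$$
So Proposition \ref{prop.boundary} applies for every $r>1$.
\end{proof}

From now on $M$ is closed and connected, and $\lambda(g)$ denotes the lowest eigenvalue of $-4\Delta+R$. We have $\lambda(g)\geq\min R$, with equality only if $R$ is constant.

\begin{thm}\label{thm.spectral}
If $\lambda(g)>0$, then every smooth map $F:M\to\R^m$ satisfies
$$
\lambda(g)\,\fr(F)^2\leq\frac{n-1}n\max_M\|dF\|^2\leq(n-1)\max_M|dF|^2.
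$$
\end{thm}

\begin{proof}
Only the first inequality needs proof. It is invariant under scaling of $g$, so we assume $\lambda(g)=n(n-1)$. Let $e^{\phi/2}$ be a first eigenfunction. Then $S(g,\phi)=n(n-1)$ by \eqref{ground.state}. We have to show that $\fr(F)\leq r$ whenever $nr>\max\|dF\|$.

Let $a:\R\to[1,\infty)$ be the Schwarzschild profile, defined by
$$
a''=\frac{n-1}2\,a^{-n},\qquad a(0)=1,\qquad a'(0)=0.
$$
It satisfies $(a')^2=1-a^{1-n}$. In particular $a'(-1)<0$ and $a'(t)\to1$ as $t\to\infty$. Choose $0<\beta<1$ and $T>0$ such that
$$\max\|dF\|<nr\beta\, a'(T).$$

On $Y=M\times[-1,T]$ we consider the metric $\bar g=dt^2+\beta^2a^2g$ and the weight $\phi$, taken independent of $t$. The warped product formula gives
$$
S(\bar g,\phi)=\frac{S(g,\phi)}{\beta^2a^2}-n(n-1)\frac{(a')^2}{a^2}-2n\frac{a''}{a}=\frac{n(n-1)}{a^2}\Big(\frac1{\beta^2}-1\Big)>0.
$$
The two boundary components have
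$$
H_\phi=\frac{na'(T)}{a(T)}\ \mbox{ on } M\times\{T\},\qquad H_\phi=-\frac{na'(-1)}{a(-1)}>0\ \mbox{ on } M\times\{-1\}.
$$
Define $\bar F:\partial Y\to\R^m$ to be $F$ on the first component and a constant in $F(M)$ on the second. The maps $\bar F$ and $F$ have the same image and define the same homology class in it, up to sign. Hence $\fr(\bar F)=\fr(F)$. On $M\times\{T\}$ we have
$$\|d\bar F\|_{\bar g}=\frac{\|dF\|_g}{\beta a(T)}<rH_\phi,$$
and on the other component $\|d\bar F\|_{\bar g}=0<rH_\phi$. Proposition \ref{prop.boundary} gives $\fr(F)\leq r$.
\end{proof}

We can now prove Theorem \ref{main.1}. As in \cite{MN}, the equality case is studied by moving the metric in the direction of the Ricci flow. Here the first variation is enough.

\begin{thm}\label{thm.rigidity}
Suppose $R\geq n(n-1)$. Then $W(M,g)\leq1$, with equality if and only if $(M,g)$ is the unit sphere. A $1$-Lipschitz map has filling radius one if and only if it is an isometry onto a round unit sphere in an affine $(n+1)$-plane.
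\end{thm}

\begin{proof}
Let $h$ be any metric on $M$ with $\lambda(h)>0$. If $F$ is smooth and $1$-Lipschitz for $g$, then $|dF|_h^2\leq\mathrm{tr}_hg$. Theorem \ref{thm.spectral}, applied to $h$, therefore gives
\begin{equation}\label{two.metrics}
\lambda(h)\,W(M,g)^2\leq(n-1)\max_M\mathrm{tr}_hg.
\end{equation}
Taking $h=g$ we obtain $W(M,g)\leq1$.

Assume $W(M,g)=1$. Then $\lambda(g)=n(n-1)$, and so $R\equiv n(n-1)$. Consider the metrics $g_t=g-tE$, where $E=\ric-(n-1)g$. Since $E$ is traceless,
$$\mathrm{tr}_{g_t}g=n+O(t^2).$$
The eigenvalue $\lambda(g_t)$ is simple, and at $t=0$ its eigenfunction is constant. Its derivative at $t=0$ is thus the average of
$$\frac{\partial}{\partial t}R_{g_t}\Big|_{t=0}=-\dv\,\dv E+|E|^2.$$
Using \eqref{two.metrics} with $h=g_t$ we get
$$
n(n-1)+\frac t{\vol(M,g)}\int_M|E|^2\leq n(n-1)+O(t^2).
$$
Hence $E=0$, that is, $\ric=(n-1)g$. On the other hand, Proposition \ref{prop.volume} gives $\vol(M,g)\geq\vol(S^n)$. By the equality case of Bishop's volume comparison theorem, $(M,g)$ is the unit sphere.

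If a $1$-Lipschitz map has filling radius one, then $W(M,g)=1$ and so $M=S^n$. Lemma \ref{lemm.round} identifies these maps, and it also shows that $W(S^n)=1$.
\end{proof}

\begin{cor}\label{cor.critical}
Let $M^n\subset\R^m$ be a closed connected submanifold with $R\geq n(n-1)$ which is not a round unit sphere in an affine $(n+1)$-plane. Then there is a critical point $y$ with $\dist(y,M)<1$.
\end{cor}

\begin{proof}
The inclusion $\iota$ is $1$-Lipschitz, so $\fr(\iota)<1$ by Theorem \ref{thm.rigidity}. Now apply Proposition \ref{prop.critical}.
\end{proof}

\appendix

\section{Graph estimates}

The two statements in this appendix are known (see Section 3 of \cite{OAI-volume}). We give the proofs because the formulas are used again in Appendix \ref{app.complete}.

Let $v$ be a smooth function on a weighted manifold $(X,g,\phi)$, and set
$$
J=\sqrt{1+|dv|^2},\qquad U=\frac{\nabla v}J,\qquad b=\dv_\phi U,\qquad g'=g+dv^2.
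$$
We identify $(X,g')$ with the graph of $v$ in $X\times\R$. Let $A$ be its second fundamental form, and let $\Delta'$ be the weighted Laplacian of $(X,g',\phi)$. We put
$$P=|A|^2+(\ric-\nabla^2\phi)(U,U).$$

\begin{lemm}\label{lemm.graph}
We have
\begin{equation}\label{jacobi}
\Delta'\log J=P+U(b)+|d\log J|_{g'}^2,\qquad\Delta'v=\frac bJ,
\end{equation}
and
$$
S(g',\phi-\log J)\geq S(g,\phi)+b^2+2U(b).
$$
\end{lemm}

\begin{proof}
The graph has unit normal $\nu=(U,-1/J)$, and its weighted mean curvature is $H+\partial_\nu\phi=b$. The second identity in \eqref{jacobi} is the usual formula for the Laplacian of the height function.

Downward translation preserves the metric and the weight of $X\times\R$. Its normal speed is $1/J$, and its tangential part projects to $-U/J$. The variation formula for weighted mean curvature therefore reads
$$-(\Delta'+P)\frac1J-\frac{U(b)}J=0,$$
which is the first identity in \eqref{jacobi}.

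The Gauss equation and the decomposition of $\Delta\phi$ along the graph are
\begin{align*}
R_{g'}&=R_g-2\ric(U,U)+H^2-|A|^2,\\
\Delta_{g'}\phi&=\Delta_g\phi-\nabla^2\phi(U,U)-H\partial_\nu\phi.
\end{align*}
Together with $|d\phi|_{g'}^2=|d\phi|_g^2-(\partial_\nu\phi)^2$, they give
$$S(g',\phi)=S(g,\phi)+b^2+|A|^2-2P.$$
By \eqref{weight.change} and \eqref{jacobi}, subtracting $\log J$ from the weight adds $2P+2U(b)+|d\log J|_{g'}^2$ to this quantity. The inequality follows.
\end{proof}

\begin{prop}\label{prop.existence}
Suppose $X$ is closed. Let $\mu>0$, let $G\in C^\infty(X)$, and let $\vartheta:\R\to\R$ be an increasing diffeomorphism. Then there is $v\in C^\infty(X)$ with $|\vartheta(v)-G|<\pi/2$ and
$$
\dv_\phi U=\mu\tan(\vartheta(v)-G).
$$
\end{prop}

\begin{proof}
We replace $G$ by $sG$, $0\leq s\leq1$, and use the continuity method. For $s=0$ a constant is a solution. The right side has positive derivative in $v$, so the linearized operator is invertible by the maximum principle. It remains to find a priori estimates.

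The functions $v_\pm=\vartheta^{-1}\big(sG\pm(\pi/2-\eta)\big)$ are bounded in $C^2$, uniformly in $s$ and in $\eta\in(0,1)$. For small $\eta$ they are therefore a strict supersolution and a strict subsolution. Comparison at an extremum of $v-v_\pm$ gives $|\vartheta(v)-sG|\leq\pi/2-\eta$. In particular $v$ is bounded and $\vartheta'(v)$ is bounded away from zero.

Next,
\begin{equation}\label{Ub}
U(b)=\mu\sec^2(\vartheta(v)-sG)\Big(\vartheta'(v)\big(J-J^{-1}\big)-s\,U(G)\Big).
\end{equation}
At a maximum of $J$, \eqref{jacobi} gives $U(b)\leq-P\leq C$, and this bounds $J$. The equation is now uniformly elliptic, and the estimates of De Giorgi--Nash and Schauder \cite{GT} bound all derivatives.
\end{proof}

\section{Complete graphs}\label{app.complete}

We use the blow-up of a graph, as in \cite{SY} and \cite{Eichmair}, to discard a region where there is no curvature bound.

\begin{prop}\label{prop.complete}
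Let $(X,g,\phi)$ be a closed weighted manifold, let $\mu>0$, and let $G:X\to[-\pi,\pi]$ be smooth with $|dG|\leq\mu/2$. Then there are an open set $X'$ with
$$\{G=\pi\}\subset X'\subset\{G>-\pi\},$$
a complete metric $g'\geq g$ on $X'$, and $\phi'\in C^\infty(X')$ such that
$$S(g',\phi')\geq S(g,\phi)-\mu^2.$$
\end{prop}

\begin{proof}
For $0<\varepsilon<1$ let $v=v_\varepsilon$ be given by Proposition \ref{prop.existence} with $\vartheta(v)=e^v+\varepsilon v$, and write $\xi=\vartheta(v)-G\in(-\pi/2,\pi/2)$. The constants below do not depend on $\varepsilon$. Since $\vartheta(v)<3\pi/2$, we have $e^v<3\pi/2$.

At a maximum of $\log J+v$, the identities \eqref{jacobi} and \eqref{Ub} give
$$
0\geq P+U(b)+\frac bJ\geq-C+\mu\sec^2\xi\,\Big(e^v(J-1)-|dG|-1\Big).
$$
Hence $e^vJ\leq C$ on $X$, and the functions $e^{v_\varepsilon}$ are uniformly Lipschitz. Along a sequence $\varepsilon\to0$ they converge uniformly to a Lipschitz function $\omega\geq0$. Put $X'=\{\omega>0\}$. Where $G=\pi$ we have $e^v+\varepsilon v>\pi/2$, so $\omega\geq\pi/2$. Where $G=-\pi$ we have $\varepsilon v<-\pi/2$, so $\omega=0$. This proves the two inclusions.

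We now show that $\xi$ stays away from $\pm\pi/2$ locally in $X'$. On a small ball with closure in $X'$, both $v$ and $dv$ are bounded for small $\varepsilon$ in our sequence. There the equation takes the form
$$
a^{ij}\partial_i\partial_j\xi=\mu\,\vartheta'(v)\tan\xi+O(1),
$$
with $a^{ij}$ bounded and uniformly elliptic, and with $\vartheta'(v)$ bounded away from zero. Let $0\leq\zeta\leq1$ be a cutoff function supported in this ball and equal to one on a smaller ball. Then $\xi+\pi\zeta$ attains its maximum at an interior point $x_1$, where the equation gives $\tan\xi(x_1)\leq C$. On the smaller ball $\xi\leq\xi(x_1)$. The same argument applies to $-\xi$, and so $|\tan\xi|\leq C$ on the smaller ball.

By elliptic estimates, $v_\varepsilon$ converges to $v=\log\omega$ smoothly on compact subsets of $X'$. The limit solves $b=\mu\tan\xi$ with $\xi=e^v-G$. Set $g'=g+dv^2$ and $\phi'=\phi-\log J$. The function $v$ is proper on $X'$ and $1$-Lipschitz for $g'$, so $g'$ is complete. Finally, Lemma \ref{lemm.graph} gives
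$$
S(g',\phi')-S(g,\phi)\geq\mu^2\tan^2\xi-2\mu\sec^2\xi\,|dG|\geq-\mu^2. \qedhere
$$
\end{proof}

\end{document}
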